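# ON THE SELF-INTERSECTION OF ENTIRE CURVES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove the Green–Griffiths conjecture for injective entire curves on all complex projective surfaces of general type. More precisely, the number of self-crossings of a Zariski dense entire curve on such a surface must grow at least like the square of its area.

A curve with fewer crossings would generate a strongly approximable laminar current. We rule this out by studying the self-intersection of that current, with no assumption on its potential.

## 1. Introduction

Ahlfors' length–area method attaches to an entire curve $f:\mathbb C\to X$ in a projective surface some positive closed currents, which stand in for its homology class. E. Bedford, M. Lyubich and J. Smillie [BLS], and then S. Cantat [Ca], showed that these currents are laminar when $f$ is injective. R. Dujardin [Du] singled out a quantitative form of this property, *strong approximability*, and proved that it forces the self-intersection to vanish when the potential is continuous. He also asked what the self-intersection of a laminar current consists of when it does not vanish. In the applications of these works, $f$ parametrizes a stable manifold and the regularity of the potential comes from the dynamics.

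We apply these ideas to the conjecture of Green and Griffiths [GG], according to which no entire curve in a surface of general type is Zariski dense. Here the currents may have Lelong numbers, live on pluripolar sets, or charge infinitely many curves.

A *crossing* of $f$ is an isolated point of $\{(\zeta,\zeta')\in\mathbb C^2 : f(\zeta)=f(\zeta')\}$. Fix a Kähler form $\omega$. We measure area and count crossings with logarithmic weights:
$$W_r(\zeta)=\Big(\log^+\frac{r}{\max(1,|\zeta|)}\Big)^2,\qquad A(r)=\int W_r\,f^*\omega,\qquad \Delta(r)=\sum_{\text{crossings}}W_r(\zeta)W_r(\zeta').$$

**Theorem.** *Let $X$ be a smooth complex projective surface of general type, and let $f:\mathbb C\to X$ be a holomorphic map with Zariski dense image. Then*
$$\liminf_{r\to\infty}\frac{\Delta(r)}{A(r)^2}>0 .$$
*In particular, every injective entire curve in $X$ is contained in a rational curve.*

For instance, a very general surface of degree at least 5 in $\mathbb P^3$ has no rational curve [Xu], so it contains no injective entire curve at all. Likewise, an injective entire curve in $\mathbb P^2$ which omits a smooth curve of degree at least 5 is algebraically degenerate, since it lifts to the cyclic cover branched along that curve.

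The known cases of the conjecture mostly restrict the surface: maximal Albanese dimension [Lu], $c_1^2>c_2$ [McQ], very general surfaces of large degree in $\mathbb P^3$ [DEG, Pa]. The closest result we know that holds on all surfaces of general type is M. McQuillan's theorem on curves tangent to a foliation [McQ, Br], and we will use it. Our theorem is also the transcendental counterpart of the bounds of S. Lu and Y. Miyaoka [LM, Mi] for rational and elliptic curves with few singularities. Their proofs apply a Bogomolov–Miyaoka–Yau inequality to the complement of the curve, which is not available for an entire curve. We do not settle the full conjecture: curves with quadratically many crossings are not excluded.

The paper is organized as follows. In Section 2 we associate a laminar current to a supposed counterexample. In Section 3 we show that the self-intersection of its diffuse part can be made arbitrarily small by blowing up points. In Section 4 we deduce that the diffuse part is zero. Section 5 deals with the remaining case of a countable sum of algebraic curves.

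## 2. Definitions and preliminary constructions

We write $dd^c=\frac i\pi\partial\bar\partial$, $\mathbb D_t=\{|\zeta|<t\}$, and $|d\zeta|^2$ for Lebesgue measure. The mass and trace measure of a current are $\mathbf M(T)$ and $\|T\|$. The Fubini–Study form of mass 1 on $\mathbb P^1$ is $\omega_1$, and $H$ is a hyperplane class on $X$. The letter $C$ denotes various constants.

From now on $f$ is Zariski dense, and we assume for contradiction that
$$\Delta(r_n)=o(A(r_n)^2)\quad\text{for some sequence } r_n\to\infty .$$
We put $W_n=W_{r_n}$ and pass to subsequences freely.

### The current

We have $W_r=\int_1^r\mathbf 1_{\mathbb D_t}\,d\alpha_r(t)$, where $d\alpha_r=2\log(r/t)\,dt/t$. Also $A(r)\ge c\log^2 r$ for some $c>0$. If $u$ is a difference of subharmonic functions, Jensen's formula reads
$$\int W_r\,dd^cu=\frac1\pi\int_{1<|\zeta|<r}u\,\frac{|d\zeta|^2}{|\zeta|^2}-\frac{\log r}{\pi}\int_0^{2\pi}u(e^{i\theta})\,d\theta .$$
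For a curve $E\subset X$ it gives the First Main Theorem,
$$\sum_{f(\zeta)\in E}W_r(\zeta)\le\int W_r\,f^*c_1(E)+O(\log r), \tag{1}$$
uniformly when $E$ moves in a linear system. Applying $\log x\le x$ to $x=\varepsilon W_r|\zeta|^2e^{2u}$, we also get, for large $r$,
$$\int W_r\,dd^cu\le\varepsilon\int W_r\,e^{2u}|d\zeta|^2+C(\varepsilon,u)\log r. \tag{2}$$

By (1), applied to the exceptional curves, the lift of $f$ to any blow-up of $X$ has weighted area $O(A(r))$. Let $\mathrm{pr}:\hat X\to X$ be the bundle of tangent lines, and $\xi=c_1(\mathcal O_{\hat X}(1))$. By (2) with $u=\log\|f'\|$, which is McQuillan's tautological inequality, the tangent lift $\hat f:\mathbb C\to\hat X$ also has weighted area $O(A(r))$. Since $\int|\nabla\sqrt{W_r}|^2=2\pi\log r$, any holomorphic map $h$ of weighted area $O(A(r))$ satisfies
$$\int\operatorname{length}\big(h(\partial\mathbb D_t)\big)\,d\alpha_r(t)=\int|\nabla W_r|\,\|h'\|\,|d\zeta|^2=o(A(r)). \tag{3}$$

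So $f_*(W_n)/A(r_n)$ and $\hat f_*(W_n)/A(r_n)$ converge to positive closed currents $T$ on $X$ and $T'$ on $\hat X$, of bidimension $(1,1)$. By (1), $E\cdot T\ge0$ for every curve $E$. Since $K_X$ is big,
$$K_X\cdot T>0. \tag{4}$$

An *Ahlfors current* of $h$ is a limit of normalized currents of integration on disks $h(\mathbb D_t)$ whose ratio of boundary length to area tends to 0. Up to a constant factor, $T$ and $T'$ are barycenters of Ahlfors currents. To see this, choose $t$ with probability proportional to $\operatorname{area}(h(\mathbb D_t))\,d\alpha_{r_n}(t)$, take a limit of the laws of the normalized currents, and use (3). The following results therefore apply to $T$ and $T'$.

**Theorem 2.1** (Duval). *Consider an Ahlfors current of an entire curve $h$ in a projective manifold.*

*i. [Dv1] Any irreducible algebraic curve that it charges is rational or elliptic.*

*ii. [Dv2] If it charges a compact set $K$, then some entire curve meets $K$ in a set of positive area.*

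The entire curve in (ii) is constructed in [Dv2] by reparametrizing the given disks. Thus near a generic point it is a uniform limit of reparametrized pieces of $h$.

### The projection

**Lemma 2.2.** *After blowing up finitely many points, we may assume that there is a morphism $\pi:X\to\mathbb P^1$, with nondegenerate critical points, such that:*

*a. the only positive closed current $T_0\le T$ with $T_0\wedge\pi^*\omega_1=0$ is zero;*

*b. the measure $\pi_*\|T\|$ has finite logarithmic energy;*

*c. $\int d(x,p)^{-2}\,d\|T\|(x)<\infty$ at every critical point $p$.*

**Proof:** Choose a pencil $\pi$ of hyperplane sections at random. Almost surely it is a Lefschetz pencil, and the potential of $T$ is finite at its base points and critical points. This gives (c). The mean of $\log d(\pi x,\pi y)$ is at least $\log d(x,y)-C$, and $\|T\|(B(x,t))\le Ct^2$. So (b) holds almost surely.

Blow up the base points and use the Kähler form $\omega+\pi^*\omega_1$. The lift of $f$ has no new crossings. The new current is the strict transform of $T$ plus a combination of the exceptional curves $E_i$, so (b) and (c) persist. A current $T_0$ as in (a) does not charge the sections $E_i$. Its image has zero Lelong number at the base points, so $E_i\cdot T_0=0$. Since $\{\omega\}=\{\pi^*\omega_1\}+\sum E_i$, the mass of $T_0$ is zero. $\square$

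Put $g=\pi\circ f$ and $A_n=\int W_n\,g^*\omega_1$. By (a), $A_n$ is comparable to $A(r_n)$. We now normalize by $A_n$, so that $\int T\wedge\pi^*\omega_1=1$. By (1),
$$\sum_{g(\zeta)=z}W_n(\zeta)\le(1+o(1))A_n\quad\text{uniformly in } z. \tag{5}$$

### Good components

Embed the new surface $X$ in a projective space, with general coordinates $x_i$. We call the union of the hyperplane sections $\{x_i=0\}$ and $\{x_i=x_j\}$ a *Montel curve*: holomorphic disks which avoid it form a normal family in $X$. Let $B$ be the union of a Montel curve and the singular fibers of $\pi$.

For $\delta=4^{-l}$, let $\mathcal D_\delta$ be the family of spherical disks of radius $\delta$ centered on a maximal $\delta/4$-separated subset of $\mathbb P^1$. Choose a partition of unity $(\theta_D)_{D\in\mathcal D_\delta}$, with $\theta_D$ supported in $\frac12D$ and $|d\theta_D|\le C/\delta$. Only these countably many disks will be used.

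A *good component* over $D$ is a bounded component of $g^{-1}(D)$ which avoids $f^{-1}(B)$ and is mapped biholomorphically onto $D$. It defines a section $\sigma:D\to X$ of $\pi$, to which we give the weight $A_n^{-1}\inf W_n$, the infimum being taken over the component. We obtain measures $\nu_{D,n}$ on a compact space of sections. We may assume that $\nu_{D,n}\to\nu_D$, and we put $b(D)=1-\mathbf M(\nu_D)$.

The next statement is the strong approximability of [Du], obtained as in [BLS, Ca].

**Proposition 2.3.**

*i. We have $b(D)\ge0$, and $\sum b(D_j)\le C$ for disks with disjoint closures. In particular $\sum_{D\in\mathcal D_\delta}b(D)\le C$.*

*ii. The pairs of distinct sections that meet have $\nu_{D,n}\otimes\nu_{D,n}$-measure $o(1)$. The sections in $\operatorname{Supp}\nu_D$ are pairwise disjoint.*

**Proof:** The inequality $b(D)\geq0$ follows from (5). Let $a(t)$ and $l(t)$ be the area and boundary length of $g(\mathbb D_t)$. By Ahlfors' covering theorems [Ha, Ch. 5], $\mathbb D_t$ contains at least $(N-2)a(t)-O(l(t))$ islands over $D_1,\dots,D_N$, and their total degree is at most $Na(t)+O(l(t))$. So at least $(N-4)a(t)-O(l(t))$ of them are univalent. Discard those meeting $f^{-1}(B)$, integrate against $\alpha_{r_n}$, and use (1) and (3). This proves (i).

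Two distinct sections that meet give a crossing, so such pairs have measure at most $\Delta(r_n)/A_n^2$. Since isolated intersections persist under perturbation, (ii) follows. $\square$

Let $\hat\sigma$ be the tangent lift of a section $\sigma$, and put
$$\hat T_D=\int[\hat\sigma]\,d\nu_D(\sigma),\qquad \hat T^\delta=\sum_{D\in\mathcal D_\delta}\theta_D\hat T_D,\qquad \mathbf n_z^\delta=\sum_{D\in\mathcal D_\delta}\theta_D(z)\,\nu_D .$$
We view $\mathbf n_z^\delta$ as a measure on 1-jets of sections at $z$. If $D\in\mathcal D_\delta$, $D'\in\mathcal D_{\delta/4}$ and $\frac12D$ meets $\frac12D'$, then $D'\subset D$, and $\nu_{D'}$ dominates the restriction of $\nu_D$. So as $\delta\to0$, the currents $\hat T^\delta$ increase to a current $\hat T\le T'$, and the measures $\mathbf n_z^\delta$ increase to a measure $\mathbf n_z$.

**Proposition 2.4.** *The current $\hat T$ is closed, $\mathrm{pr}_*\hat T=T$, and $\mathbf n_z$ is a probability measure for almost every $z$.*

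**Proof:** By Proposition 2.3, $\int\hat T^\delta\wedge\pi^*\omega_1\ge1-C\delta^2$. This gives the last assertion. Next,
$$d\hat T^\delta=\sum_{D\in\mathcal D_\delta} d\theta_D\wedge(\hat T_D-\hat T^{4\delta}),$$
and $0\le\hat T_D-\hat T^{4\delta}\le\hat T-\hat T^{4\delta}$ over $\frac12D$. By Cauchy–Schwarz,
$$\mathbf M(d\hat T^\delta)\le C\delta^{-1}(C\delta^2)^{1/2}\,\mathbf M(\hat T-\hat T^{4\delta})^{1/2}\longrightarrow0 .$$
Finally, apply Lemma 2.2(a) to $T-\mathrm{pr}_*\hat T$. $\square$

Write the Siu decomposition as
$$T=S+\sum_i a_i[R_i],\qquad a_1\ge a_2\ge\cdots,$$
where $S$ is *diffuse*, that is, charges no curve. Put $\Gamma_k=R_1\cup\dots\cup R_k$.

The atoms of $\nu_D$ lie in the $R_i$, and the $R_i$ contain only countably many sections over $D$. So $S$ is obtained by replacing each $\nu_D$ by its non-atomic part $\nu_D^c$. The same replacement turns $\hat T$ into a current $\hat S$, and $\mathbf n_z$ into a measure $\mathbf s_z$. These are the restrictions of $\hat T$ and (for almost every $z$) of $\mathbf n_z$ over $X\setminus\bigcup R_i$. By the Skoda–El Mir theorem, $\hat S$ is closed. It does not charge the preimage of any curve of $X$.

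## 3. Self-intersection of the diffuse part

The class of a diffuse positive closed current on a projective surface is nef [De]. The next result does not use the assumption that $X$ is of general type.

**Theorem 3.1.** *For every $\varepsilon>0$ there is a composition of point blow-ups $Y\to X$ such that the strict transform $S_Y$ of $S$ satisfies $\{S_Y\}^2\le\varepsilon$.*

This takes the place of Corollaire 4.3 of [Du]. We will soften the potential of $S$ along the fibers of $\pi$. The curvature of the new potential along a leaf is governed by ratios of distances between three neighboring leaves, which omit $0$, $1$ and $\infty$. The use of such ratios is reminiscent of K. Yamanoi's work [Ya].

Cover $X$ by finitely many open sets $U$, with $U\Subset U'\Subset U''$ and $U''$ a small ball, each critical point lying in only one $\overline{U''}$. On $U''$, let $z$ be a bounded affine coordinate on the base. If $U''$ contains no critical point, complete $z$ to coordinates $(z,w)$. Around a critical point, write $z=x_1x_2$ and take the multivalued coordinate $w=\log x_1$ off the singular fiber. In both cases $dz\wedge dw$ is a holomorphic volume form on $U''$. We multiply $w$ by a large constant, so that the disks of radius 2 in the $w$ direction centered in $U$ are embedded in $U'$.

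Fix such a chart. Consider three 1-jets of sections at $z$, with $\sigma_0(z)\in U$, such that $\sigma_1(z)$ and $\sigma_2(z)$ lie in the open unit $w$-disk about $\sigma_0(z)$. Put $h_i=w\circ\sigma_i-w\circ\sigma_0$ and
$$\Lambda(\sigma_0,\sigma_1,\sigma_2)=\frac{|h_1'h_2-h_2'h_1|^2}{(|h_1|^2+|h_2|^2)^2}.$$
This is the squared spherical derivative of $h_1/h_2$. We put $\Lambda=0$ for all other triples, and when $h_1(z)=h_2(z)=0$. Then $\Lambda$ is lower semicontinuous.

**Lemma 3.2.** *For every $q\geq 3$,*
$$\int|dz|^2\int\max_{1\le i,j,k\le q}\Lambda(\sigma_i,\sigma_j,\sigma_k)\;d\mathbf n_z^{\otimes q}\le Cq .$$

**Proof:** Let $\mathcal Y$ be the set of $(\zeta_1,\dots,\zeta_q)\in\mathbb C^q$ such that:

- the $g(\zeta_i)$ have a common finite value $z$;
- $g'(\zeta_i)\neq0$ and $f(\zeta_i)\notin B$ for every $i$;
- no pair $(\zeta_i,\zeta_j)$ is a crossing.

This is a hyperbolic Riemann surface, unramified over the $z$-plane. Let $\lambda|dz|$ be its Poincaré metric, so that $\Delta\log\lambda=\lambda^2$. Let $\rho(y)\le1$ be the radius of the largest schlicht disk centered at $y$, capped at 1.

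We claim that
$$\max\Lambda\le C\lambda^2\qquad\text{and}\qquad|\nabla\log\lambda|\le4/\rho. \tag{6}$$
Pull back to the universal covering disk centered at $y$. The maps $f(\zeta_i)$ avoid $B$, so they are equicontinuous. A triple with $\Lambda\ne0$ therefore stays in $U''\setminus B$ on a subdisk of fixed radius. There, each of $h_1$, $h_2$, $h_1-h_2$ is identically zero or nowhere zero, because crossings were removed. So $h_1/h_2$ is constant or omits $0,1,\infty$, and Montel's theorem gives the first inequality. The second is Bieberbach's inequality for the lift of the schlicht disk to the universal cover.

Put on $\mathcal Y$ the measure $\mathfrak m_n=A_n^{-q}\prod_iW_n(\zeta_i)\,|dz|^2$. By (5), its fibers have mass at most $1+o(1)$. By Proposition 2.3, the $q$-tuples of good components over $D$ with no crossing have total weight at least $1-q\,b(D)-o(1)$. Summing over a cover $\mathcal D_{\delta'}$ with $\delta'$ comparable to $\delta$, we get, for $z$ in a bounded set,
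$$\mathfrak m_n(\rho<\delta)\le Cq\delta^2+o(1). \tag{7}$$

Let $\eta(z)$ be a cutoff equal to 1 on $\pi(U)$. Let $\theta$ vanish on $[0,1]$ and equal 1 on $[2,\infty)$. The function
$$\Theta=\eta(z)\,\theta(\rho/\delta)\,A_n^{-q}\prod_iW_n(\zeta_i)$$
is Lipschitz with compact support in $\mathcal Y$. Hence
$$\int\Theta\lambda^2|dz|^2=-\int\nabla\Theta\cdot\nabla\log\lambda\;|dz|^2 .$$
We estimate the right side using (6). The derivative of $\theta$ contributes $Cq+o(1)$, by (7). So does the derivative of $\eta$, by (7) summed over dyadic scales. The derivatives of $W_n$ contribute $o(1)$, by (3) and (5). Therefore
$$\limsup_n\int_{\rho\ge2\delta}\max\Lambda\;d\mathfrak m_n\le Cq,$$
with $C$ independent of $\delta$.

Over $\frac12D$, the tuples of good components with no crossing have $\rho$ bounded below in terms of the radius of $D$. Lower semicontinuity and Fatou's lemma now give the required bound with $\mathbf n_z^\delta$ in place of $\mathbf n_z$. We conclude by monotone convergence. $\square$

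Define the *rank* $\mathrm{rk}_i$ of $\sigma_i$ as the $\mathbf s_z$-mass of the closed $w$-disk of center $\sigma_0(z)$ and radius $|h_i(z)|$. The next lemma says that triples of neighbors contribute little.

**Lemma 3.3.** *For $0<a\le b\le1$,*
$$\int|dz|^2\int_{\mathrm{rk}_1\le a,\ \mathrm{rk}_2\le b}\Lambda\;d\mathbf s_z^{\otimes3}\le C\,a^{1/2}b^{5/6}.$$

**Proof:** Fix $z$. Given $\sigma_0$, the jets $\sigma_1$ with $\mathrm{rk}_1\le a$ have mass at most $a$. Given $\sigma_1$, the jets $\sigma_0$ with $\mathrm{rk}_1\le a$ have mass at most $6a$. Indeed, cut the $w$-plane into six equal sectors with vertex $\sigma_1(z)$. The disk attached to a point of a sector contains all points of that sector which are no farther from the vertex.

Let $\mathcal N$ be the set of triples of jets based outside $\bigcup R_i$, with $\Lambda\neq 0$, $\mathrm{rk}_1\le a$ and $\mathrm{rk}_2\le b$. Draw three independent samples from $\mathbf n_z$, of sizes
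$$q_0=q_1=\lceil a^{-1/2}b^{-1/6}\rceil,\qquad q_2=\lceil b^{-2/3}\rceil\le q_0 .$$
Let $N$ be the number of triples in $\mathcal N$ with one member in each sample, in this order. Conditionally on the values of any one triple belonging to $\mathcal N$, the expectation of $N$ is at most
$$1+C(q_0a+q_1a+q_2b+q_0q_1q_2\,ab)\le C_1 .$$
So $N\le2C_1$ with conditional probability at least $1/2$. It follows that
$$\tfrac12\,q_0q_1q_2\int_{\mathcal N}\Lambda\,d\mathbf s_z^{\otimes3}\le\mathbb E\Big[\mathbf 1_{N\le2C_1}\sum_{\text{triples in }\mathcal N}\Lambda\Big]\le2C_1\,\mathbb E[\max\Lambda].$$
Integrate in $z$ and apply Lemma 3.2. The resulting bound is $C/(q_1q_2)$. $\square$

We now define the softened potential. Let $\kappa$ be a radial $C^9$ probability density supported in $\frac12\le|v|\le1$, and proportional to $(1-|v|)^{10}$ near the unit circle. Put $\bar\kappa(v)=\int_{|v'|>|v|}\kappa$, so that $\kappa\le C\bar\kappa^{10/11}$. Let $u$ be a potential of $S$ in $U''$. For $x=(z,w)\in U$ and $s\le0$, set
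$$\Phi(x,s)=\int u(z,w+e^sv)\,\kappa(v)\,|dv|^2,\qquad \ell=\partial_s\Phi .$$
For almost every $z$ we have $\ell=\int\bar\kappa(e^{-s}h)\,d\mathbf s_z(\sigma)$, where $h=w(\sigma(z))-w$. Thus $\ell$ lies between the masses of the $w$-disks of radii $e^s/2$ and $e^s$ about $x$.

Let $m$ be a small power of 2. Let $\phi$ be a smooth convex function with $\phi=0$ on $[0,m]$, $\phi'=1$ on $[2m,\infty)$ and $\phi''\le2/m$. Put
$$u_m(x)=\Phi(x,0)-\int_{-\infty}^0\phi(\ell(x,s))\,ds .$$
This is an average of Kiselman's Legendre transforms [Ki], taken along the fibers. Since $\phi(t)\le(t-m)^+$,
$$u_m(x)\ge\inf_{s\le0}\big(\Phi(x,s)-ms\big). \tag{8}$$

**Proposition 3.4.** *There are finite sets $F_m\subset\mathbb P^1$, and numbers $\varepsilon_m$ tending to $0$ with $m$, with the following property. The function $u_m$ is locally $\|S\|$-integrable in $U\setminus\pi^{-1}(F_m)$, and for every test function $0\le\chi\le1$ on this open set,*
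$$\int u_m\,dd^c\chi\wedge S\le\varepsilon_m .$$

**Proof:** Let $F_m$ consist of the critical values of $\pi$ and of the points $z$ such that $b(D)\ge m/2$ for every $D\ni z$. It is finite by Proposition 2.3(i).

Near any other point, the slices of $S$ are those of $\int[\sigma]\,d\nu_D^c$, plus a remainder of mass less than $m/2$. The measure $\nu_D^c$ is non-atomic and carried by a compact family of disjoint sections. So its slices give uniformly small mass to small disks. Hence $\ell<m$ for $s\le s_0$, locally uniformly off $\pi^{-1}(F_m)$. In particular $u_m-\Phi(\cdot,0)$ is locally bounded there.

Let $\varphi$ be a global quasi-plurisubharmonic potential of $S$, and let $\bar\varphi(z)$ be its $\omega$-mean over the fiber. The restrictions of $\varphi-\bar\varphi$ to smooth fibers are locally uniformly bounded in $L^1$. So $\Phi(\cdot,0)-\bar\varphi$ is locally bounded. Up to a constant factor and a smooth term, $dd^c\bar\varphi=\pi_*(S\wedge\omega)$. The integrability of $u_m$ thus follows from Lemma 2.2(b).

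Let $\partial$ denote differentiation in the direction of a jet $\sigma_0$ through $x$. If $\Phi$ is smooth, an integration by parts in $s$ gives
$$\partial\bar\partial u_m=\big(1-\phi'(\ell)\big)\,\partial\bar\partial\Phi\,\Big|_{s=0}+\int_{-\infty}^0\phi''(\ell)\Big(\partial\bar\partial\Phi\;\partial_s^2\Phi-|\partial\partial_s\Phi|^2\Big)ds. \tag{9}$$
Since $S$ is an integral of graphs, the Levi form of $\Phi$ can be computed. With $h=w\circ\sigma-w\circ\sigma_0$ and $\kappa_s=e^{-2s}\kappa(e^{-s}h)$,
$$\partial\bar\partial\Phi=\frac\pi2\int\kappa_s|h'|^2d\mathbf s_z,\qquad \partial\partial_s\Phi=-\pi\int\kappa_s\,h'\bar h\,d\mathbf s_z,\qquad \partial_s^2\Phi=2\pi\int\kappa_s|h|^2d\mathbf s_z. \tag{10}$$

In general $\Phi$ is not smooth in $z$, so we mollify it in $z$ and pass to the limit. On $\operatorname{Supp}\chi\times[s_0,0]$, the right side of (9) is then bounded by $C(|(w\circ\sigma_0)'|^2+Q_\epsilon(z))$. Here $Q_\epsilon$ is the mollification of the locally integrable function $z\mapsto\int|(w\circ\sigma)'|^2d\mathbf s_z$, the integral being restricted to a compact part of the chart. The mollified coefficients converge for almost every $z$, uniformly in $(w,s)$. By dominated convergence, $\int u_m\,dd^c\chi\wedge S$ equals $2/\pi$ times the integral of (9), with the values (10), against $\chi\,d\mathbf s_z(\sigma_0)|dz|^2$.

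The first term of (9) contributes at most
$$C\int|dz|^2\iint_{|h|\le1}\mathbf 1_{\ell(\sigma_0(z),0)\le2m}\,|h'|^2\,d\mathbf s_z\,d\mathbf s_z .$$
Without the indicator function this integral is finite. This is clear in a regular chart. In a critical chart, compute $h'$ using the larger of the two coordinates $x_1,x_2$, and apply Lemma 2.2(c). Moreover $\ell(\sigma_0(z),0)>0$ almost everywhere. So this contribution tends to 0 with $m$.

By Lagrange's identity, the bracket in the second term of (9) is at most
$$C\iint\kappa(e^{-s}h_1)\,\kappa(e^{-s}h_2)\,\Lambda\;d\mathbf s_z\,d\mathbf s_z .$$
A given triple contributes only for $s$ in an interval of length $\log2$. If $\phi''(\ell)\neq0$, then $\bar\kappa(e^{-s}h_i)\,\mathrm{rk}_i\le\ell\le2m$, and so
$$\kappa(e^{-s}h_i)\le C\min(1,m/\mathrm{rk}_i)^{10/11}.$$
Split the ranks dyadically and apply Lemma 3.3. The second term contributes at most
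$$\frac Cm\sum_{\substack{m\le a\le b\le1\\ \text{dyadic}}}\Big(\frac ma\Big)^{10/11}\Big(\frac mb\Big)^{10/11}a^{1/2}b^{5/6}\le Cm^{1/3}. \qquad\square$$

**Proof of Theorem 3.1:** Write $S=\vartheta+dd^c\varphi$ with $\vartheta$ smooth. In each chart, $u-\varphi$ is smooth, and we set $\varphi_m^U=u_m-(u-\varphi)$. Where $\varphi$ is finite,
$$\varphi_m^U-\varphi=\int_{-\infty}^0\big(\ell-\phi(\ell)\big)\,ds .$$
The function $t-\phi(t)$ is nondecreasing, with values in $[0,2m]$. On the overlap of two charts, the functions $\ell$ bound each other after a fixed shift in $s$. Hence the functions $\varphi_m^U$ differ by at most $Cm$. This extends to all points of almost every fiber, by continuity along the fiber. Let $\varphi_m$ be their minimum.

Choose a cutoff $\eta$ on $\mathbb P^1$ as follows. In a coordinate centered at each point of $F_m$, it vanishes for $|z|\le t_1$, equals 1 for $|z|\ge t_0$, and is affine in $\log|z|$ in between. We smooth it by averaging over dilations of ratio in $[1,2]$. We keep $t_0$ fixed and let $t_1\to0$. The mass of $dd^c\eta$ and the Dirichlet energy of $\eta$ then tend to 0.

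Let $(\chi_U)$ be a partition of unity on $X$. The measures $dd^c(\eta\chi_U)\wedge S$ have mass at most $C$ for small $t_1$. Applying Proposition 3.4 to each $\eta\chi_U$ and summing, we find
$$\int\eta\,\vartheta\wedge S+\int\varphi_m\,dd^c\eta\wedge S\le C(\varepsilon_m+m). \tag{11}$$

We now compare $\varphi_m$ with a function having analytic singularities, as in Demailly's approximation [De]. Let $k\ge1/m$, and let $\mathcal I$ be the sheaf of holomorphic germs $\gamma$ such that $|\gamma|^2e^{-2k\varphi}$ is integrable. It is coherent. Its zero set is finite, by the theorems of Skoda and Siu, since $S$ is diffuse. Blow up points until $\mathcal I\cdot\mathcal O_Y=\mathcal O_Y(-G)$. Choose a smooth metric on $\mathcal O_Y(G)$, and put
$$\psi=\tfrac1k\log\|s_G\|,\qquad \vartheta_k=\vartheta-\tfrac1kc_1(G).$$

The Ohsawa–Takegoshi theorem gives $\varphi\le\psi+C_k$. So the divisorial part of the pull-back of $S$ is at least $G/k$. As $\{S_Y\}$ is nef, and $dd^c\psi\ge\vartheta_k-\vartheta$, we obtain
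$$\{S_Y\}^2\le\int\vartheta_k\wedge S_Y,\qquad \int\eta\,\vartheta_k\wedge S_Y\le\int\eta\,\vartheta\wedge S+\int\psi\,dd^c\eta\wedge S. \tag{12}$$

Let $\gamma$ be one of finitely many generators of $\mathcal I$ near $\overline{U'}$. The submean inequality for $\log|\gamma|$ and the concavity of the logarithm give
$$2\log|\gamma(x)|-2k\Phi(x,s)\le\log\big(Ce^{-2s}I(z)\big).$$
Here $I(z)$ is 1 plus the sum, over charts and generators, of the fiber integrals $\int|\gamma|^2e^{-2ku}|dw|^2$. It is an integrable function of $z$. By (8), and since $k\ge1/m$,
$$\psi-\varphi_m\le\tfrac1{2k}\log I(z)+C_k .$$

The mean of $\log I$ on the annulus $t_1<|z|<2t_1$ is at most $2\log(1/t_1)+O(1)$. Near a point of $F_m$, the measure $dd^c\eta$ is $1/\log(t_0/t_1)$ times the difference of two probability measures. The positive one is carried by this annulus and has density $O(t_1^{-2})$. The negative one is fixed. The slices of $S$ have mass at most 1, so
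$$\limsup_{t_1\to0}\int(\psi-\varphi_m)\,dd^c\eta\wedge S\le\#F_m/k .$$
Combine this with (11) and (12), recalling that $S_Y$ charges no curve. We get
$$\{S_Y\}^2\le C(\varepsilon_m+m)+\#F_m/k .$$
It remains to choose $m$ small, and then $k$ large. $\square$

## 4. Vanishing of the diffuse part

**Theorem 4.1.** *The current $S$ is zero.*

We will compute $\xi\cdot\hat S$ in two ways. The planarity of $\mathbb C$ makes it nonpositive. On the other hand, a variant of Bogomolov's argument [Bo], twisted by the class of $S_Y$, makes it positive unless $S=0$.

**Lemma 4.2.** *The current $\hat S$ charges no proper algebraic subset of $\hat X$.*

**Proof:** Otherwise it charges an irreducible surface $\Sigma$ which dominates $X$. Being of general type, $X$ contains only countably many rational and elliptic curves. So $\hat S$, and hence $T'$, charges a compact set $K\subset\Sigma$ which avoids their preimages, as well as the fibers of $\mathrm{pr}$ contained in $\Sigma$.

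Theorem 2.1(ii) gives an entire curve $h$ meeting $K$ in a set of positive area. It is contained in $\Sigma$, and $\mathrm{pr}\circ h$ is nonconstant. As a limit of pieces of $\hat f$, the curve $h$ is the tangent lift of $\mathrm{pr}\circ h$. So it is tangent to the tautological foliation of $\Sigma$.

McQuillan's theorem [McQ, Br] states that an entire curve tangent to a singular foliation on a surface of general type is not Zariski dense. Apply it to a desingularization of $\Sigma$. Then $\mathrm{pr}\circ h$ lies in a rational or elliptic curve, contrary to the choice of $K$. $\square$

We cannot simply apply the tautological inequality to $S$, since the curves $R_i$ may contribute negatively. We use instead a Riemann–Hurwitz inequality which is insensitive to the number of holes.

**Lemma 4.3.** *Let $\Omega\subset\mathbb C$ be a bounded open set with piecewise smooth boundary, and let $G$ be meromorphic near $\overline\Omega$. Say that a critical point $\zeta$ is $\epsilon$-good if the component of $G^{-1}(D(G(\zeta),\epsilon))$ containing $\zeta$ is a disk relatively compact in $\Omega$. Then the number $N$ of $\epsilon$-good critical points, counted with multiplicity, satisfies*
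$$N\le2\int_\Omega G^*\omega_1+C_\epsilon\operatorname{length}(G(\partial\Omega)).$$

**Proof:** Take a triangulation of $\mathbb P^1$ with faces of diameter less than $\epsilon$, and move it by a generic rotation. Choose a vertex $v_e$ of each edge $e$, and a vertex $v_Q$ of each face $Q$. Let $n(v)$ be the number of preimages of $v$ in $\Omega$.

Consider the plane graph formed by the preimages of the vertices and by the lifts of edges entirely contained in $\Omega$. Let $M$ be the number of half-edges whose lift reaches $\partial\Omega$. The graph has $\sum n(v)$ vertices and at least $\sum n(v_e)-M$ edges.

A boundary circle of a thin neighborhood of the graph either passes a missing half-edge, or covers some $\partial Q$. Each good critical point lies in a disk covering a face $Q$. If this disk has degree $j$, it contains $j-1$ critical points, and its single boundary circle passes through $j$ preimages of $v_Q$. So there are at most $\sum n(v_Q)-N+M$ boundary circles.

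Euler's formula, applied to each component of the graph, gives
$$N\le\sum n(v)-\sum n(v_e)+\sum n(v_Q)+2M .$$
Now average over rotations. Each $n(v)$ has mean $\int_\Omega G^*\omega_1$. By Crofton's formula, the mean of $M$ is at most $C_\epsilon\operatorname{length}(G(\partial\Omega))$. $\square$

**Proposition 4.4.** $\xi\cdot\hat S\le0$.

**Proof:** Fix $k$, $\delta$ and a pencil $\varpi$ of hyperplane sections. Let $Z$ be the union of $\Gamma_k$ and the base points of $\varpi$. Put
$$N(\varpi)=\sum_{D\in\mathcal D_\delta}\int\sum_z\theta_D(z)\;d\nu_D^c(\sigma),$$
where $z$ runs over the isolated critical points of $\varpi\circ\sigma$ with $\sigma(z)\notin Z$, counted with multiplicity. We claim that
$$N(\varpi)\le2H\cdot\Big(T-\sum_{i\le k}a_i[R_i]\Big). \tag{13}$$

By monotone convergence, we may fix $\epsilon>0$ and an open set $O\Subset X\setminus Z$, and count only the points which are $\epsilon'$-good inside $\sigma^{-1}(O)$ for some $\epsilon'>\epsilon$. These persist, as $\epsilon$-good points, on nearby sections.

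Since $Z$ is a closed complete pluripolar set, there are smooth functions $0\le\psi\le1$ which vanish near $Z$, equal 1 on $O$, and make $\int d\psi\wedge d^c\psi\wedge T$ arbitrarily small. Apply Lemma 4.3 to $G=\varpi\circ f$ on $\mathbb D_t\cap\{\psi\circ f>c\}$. Integrate against $A_n^{-1}d\alpha_{r_n}(t)\,dc$ for $0<c<1$, and let $n\to\infty$.

The area term is at most $2\int_{X\setminus Z}\varpi^*\omega_1\wedge T$, which is bounded by the right side of (13). By (3), the coarea formula and Cauchy–Schwarz, the length term is at most
$$C_\epsilon\Big(\int d\psi\wedge d^c\psi\wedge T\Big)^{1/2}.$$
This proves (13).

Now average over $\varpi$. The Gauss map sends $\hat X$ to the Grassmannian of projective lines, and pulls the Plücker form back to a form $\omega_G$ of class $\xi+2H$. By Crofton's formula, $\hat\sigma^*\omega_G$ is the mean distribution of the critical points of $\varpi\circ\sigma$. Letting $\delta\to0$ and $k\to\infty$ in (13), we get $(\xi+2H)\cdot\hat S\le2H\cdot S$. $\square$

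**Proof of Theorem 4.1:** The class of $S$ need not be algebraic, so in place of Riemann–Roch we use the following theorem of D. Popovici [Po]. If $\alpha$ and $\beta$ are nef $(1,1)$-classes on a compact Kähler threefold and $\alpha^3>3\alpha^2\beta$, then $\alpha-\beta$ contains a Kähler current.

Suppose that $S\ne0$. Since $K_X$ is big and $\{S\}$ is nef, there is $s>0$ with $(K_X-2sH)\cdot S>0$. Choose $a>0$ such that $\xi+aH$ is nef.

Let $Y$ be any blow-up of $X$, and let $\hat Y=Y\times_X\hat X$. This is a $\mathbb P^1$-bundle over $Y$, on which the direct image of $\xi^2$ is the pull-back of $K_X$. For $t>0$, consider the nef classes
$$\alpha=\xi+aH+t\{S_Y\},\qquad \beta=(a+s)H .$$
Expanding, we find
$$\alpha^3-3\alpha^2\beta=c_0+3t\,(K_X-2sH)\cdot S+3t^2\{S_Y\}^2,$$
where $c_0$ depends neither on $t$ nor on $Y$. So we can fix $t$, *independently of $Y$*, such that $\xi+t\{S_Y\}-sH$ contains a Kähler current. By [De] we may take this current with analytic singularities.

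The strict transform of $\hat S$ in $\hat Y$ has finite mass, is closed by Skoda's theorem, and projects to $S_Y$. By Lemma 4.2 it does not charge the poles of the Kähler current. Truncating the potential of the latter shows that their classes have nonnegative intersection:
$$0\le\xi\cdot\hat S+t\{S_Y\}^2-s\,H\cdot S .$$
The first term is nonpositive by Proposition 4.4, and the second can be made arbitrarily small by Theorem 3.1. This is a contradiction. $\square$

## 5. Currents carried by algebraic curves

We now know that $T=\sum a_i[R_i]$. By Theorem 2.1(i), the curves $R_i$ are rational or elliptic. There may be infinitely many of them. Put $T_{>k}=\sum_{i>k}a_i[R_i]$ and $d_k=\deg\Gamma_k$. The main theorem will follow from two estimates.

**Proposition 5.1.** *For every $k$,*
$$K_X\cdot T\le(K_X+2H)\cdot T_{>k}+2\,\Gamma_k\cdot T_{>k}.$$

**Proposition 5.2.** *If there are infinitely many curves $R_i$, then $\Gamma_k\cdot T_{>k}\to0$.*

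**Proof of the main theorem:** Whether the sum is finite or infinite, the two propositions give $K_X\cdot T\le0$, which contradicts (4). This proves the first assertion. An injective entire curve has no crossings, so it lies in an algebraic curve. That curve is rational, because $\mathbb C$ does not embed in a compact Riemann surface of positive genus. $\square$

**Proof of Proposition 5.1:** Let $\mu:Y\to X$ be obtained by blowing up points of $\Gamma_k$ and of its strict transforms, until $L=\mu^{-1}(\Gamma_k)_{\mathrm{red}}$ has simple normal crossings. Then $L\le\mu^*\Gamma_k$ and $0\le K_Y-\mu^*K_X\le\mu^*\Gamma_k$. The lift $f_Y$ of $f$ yields a current
$$T_Y=T_L+\tilde T_{>k},$$
where $T_L$ is supported on $L$ and $\tilde T_{>k}$ is the strict transform of $T_{>k}$.

Let $B'\subset Y$ be a very general Montel curve. It avoids the singular points of $L$, and it is transverse to all components of $L$ and of $\tilde T_{>k}$. Let $\lambda|d\zeta|$ be the Poincaré metric of $\mathbb C\setminus P$, where $P=f_Y^{-1}(L\cup B')$. We have
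$$dd^c\log\lambda=\frac{\lambda^2}{2\pi}|d\zeta|^2-\sum_{p\in P}\delta_p .$$
So (1) and (2) give
$$\limsup_n\frac1{A_n}\int W_n\lambda^2|d\zeta|^2\le2\pi\,(L+B')\cdot T_Y. \tag{14}$$

We pass to a limit of randomly pointed surfaces, in the manner of Benjamini and Schramm [BS]. Each unit tangent vector of $\mathbb C\setminus P$ determines a universal covering map from $\mathbb D_1$, and hence, by composition with $f_Y$, a disk $\gamma:\mathbb D_1\to Y$. These disks lie in a compact family. Give the base point the measure $A_n^{-1}W_n\lambda^2|d\zeta|^2$ and the direction the uniform law. Let $\mathbf m$ be a limit of the resulting measures on disks. Its mass is bounded by (14).

The Liouville measure is invariant under $\operatorname{Aut}(\mathbb D_1)$, and $\int|\nabla W_n|\,\lambda\,|d\zeta|^2=o(A_n)$ as in (3). So $\mathbf m$ is invariant under $\operatorname{Aut}(\mathbb D_1)$. Consequently
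$$T_Y=\frac1v\int\gamma_*[\mathbb D_{1/2}]\;d\mathbf m(\gamma),$$
where $v$ is the hyperbolic area of $\mathbb D_{1/2}$. In particular, almost every nonconstant $\gamma$ is contained in one of the curves charged by $T_Y$.

Let $R$ be such a curve, with coefficient $c$. Let $R^\circ$ be its normalization, minus the preimages of the components of $L\cup B'$ other than $R$. By Hurwitz's theorem, the nonconstant disks contained in $R$ lift to $R^\circ$. Integrate the Poincaré area form of $R^\circ$ and apply the Schwarz lemma. Writing $e$ for the Euler characteristic, we get
$$-2\pi c\,e(R^\circ)\le\mathbf m\{\gamma\text{ nonconstant},\ \gamma(\mathbb D_1)\subset R\}.$$
If $R\subset L$, then $-e(R^\circ)=(K_Y+L+B')\cdot R$. Otherwise $-e(R^\circ)\ge B'\cdot R-2$. Summing over $R$ and comparing with (14), we obtain
$$K_Y\cdot T_L\le L\cdot\tilde T_{>k}+2\sum_{i>k}a_i\le(\Gamma_k+2H)\cdot T_{>k}.$$
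Finally, by (1), $T_Y$ has nonnegative intersection with effective divisors. Hence
$$K_X\cdot T\le K_Y\cdot T_Y\le K_Y\cdot T_L+(K_X+\Gamma_k)\cdot T_{>k}. \qquad\square$$

For Proposition 5.2 we need to know that a large union of rational and elliptic curves has many singular points. This is a variant of the inequalities of [LM, Mi]. We write $m_p(\Gamma)$ for the multiplicity of $\Gamma$ at $p$.

**Lemma 5.3.** *There are $c>0$ and $d_0$ such that every reduced curve $\Gamma\subset X$ of degree $d\ge d_0$, with rational or elliptic components, satisfies*
$$\sum_{p\in\operatorname{Sing}\Gamma}m_p(\Gamma)\ge c\,d^2 .$$

**Proof:** We use the following results of A. Langer [La]. Let $(Y,\Xi)$ be a log canonical pair, with $Y$ a smooth projective surface and $K_Y+\Xi$ $\mathbb Q$-effective. Then
$$(K_Y+\Xi)^2\le3\,e_{\mathrm{orb}}(Y,\Xi).$$
Here $e_{\mathrm{orb}}$ is the integral, with respect to the Euler characteristic, of local numbers $e_y$. Away from the singular points of the support of $\Xi$, one has $e_y=1-\operatorname{mult}_y\Xi$. At these singular points, $e_y\le(1-\frac12\operatorname{mult}_y\Xi)^2$. Moreover, $e_y$ is multiplied by the degree under a finite cover which pulls $K_Y+\Xi$ back to the log canonical divisor of another such pair.

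It follows that $e_y\le0$ on a smooth branch of coefficient 1. Indeed, the local cyclic cover of any order $N$ along that branch gives $Ne_y\le1$.

Let $0<\alpha\le1$ be rational. Starting from $X$, blow up repeatedly the points where $\Xi=E+\alpha\tilde\Gamma$ is not log canonical. Here $E$ is the reduced exceptional divisor and $\tilde\Gamma$ the strict transform. This process stops on some surface $Y$.

For each blown-up point $q$, let $m_q$ be the multiplicity of $\tilde\Gamma$, put $t_q=\alpha m_q$, and let $\epsilon_q\in\{0,1,2\}$ be the number of exceptional curves through $q$. Let $P_0$ be the set of singular points of $\Gamma$ which are not blown up, and put $t_p=\alpha m_p$ for $p\in P_0$. If $\mathcal E_q$ denotes the total transform of the exceptional curve of $q$, then
$$E=\sum(1-\epsilon_q)\mathcal E_q,\qquad K_Y+E=K_X+\sum(2-\epsilon_q)\mathcal E_q .$$

The components of $\Gamma$ have genus at most 1, and $\Gamma$ has at most $\sum_{P_0}m_p+E\cdot\tilde\Gamma$ branches at its singular points. Hence
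$$e_{\mathrm{orb}}\le e(X)+\tfrac14\sum_{P_0}t_p^2-\#\{q:\epsilon_q=0\}+\sum_q(1-\epsilon_q)t_q .$$
By adjunction,
$$\tilde\Gamma^2\ge-K_X\cdot\Gamma-\sum_qm_q-2d+\sum_{P_0}m_p(m_p-1).$$
Substituting in Langer's inequality gives
$$(2\alpha-\alpha^2)K_X\cdot\Gamma-2\alpha^2d+\sum_{P_0}\big(\tfrac14t_p^2-\alpha t_p\big)+\sum_q\tau_q\le3e(X)-K_X^2,$$
where
$$\tau_q=\begin{cases}(1-\alpha)t_q-1&\text{if }\epsilon_q=0,\\ (2-\alpha)t_q-1&\text{if }\epsilon_q=1,\\ (3-\alpha)t_q&\text{if }\epsilon_q=2.\end{cases}$$

If $\epsilon_q=0$, then $t_q>1$, since the pair is not log canonical at $q$. So $\tau_q\ge-\alpha^2m_q$.

If $\epsilon_q=1$, inversion of adjunction gives $\alpha(\tilde\Gamma\cdot E)_q>1$. By Noether's formula, $\alpha(\tilde\Gamma\cdot E)_q$ is the sum of the $t_{q'}$, where $q'$ runs over $q$ and the later points of $\tilde\Gamma$ infinitely near $q$ on the same exceptional curve. These later points have $\epsilon_{q'}=2$ and are all blown up. The sum of the $\tau_{q'}$ along this chain is thus nonnegative. The chains attached to different points $q$ are disjoint.

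We conclude that
$$(2\alpha-\alpha^2)K_X\cdot\Gamma-2\alpha^2d\le3e(X)-K_X^2+\alpha^2\sum_{p\in\operatorname{Sing}\Gamma}m_p .$$
Since $K_X$ is big and $\Gamma$ is reduced, $K_X\cdot\Gamma\ge c'd-C$ for some $c'>0$. The lemma follows by taking $\alpha=N/d$, where $N$ is a large fixed integer. $\square$

**Proof of Proposition 5.2:** Let $D$ be one of our disks, and let $z\in D$. The measure $\nu_D$ is atomic, and an atom contained in $R_i$ has mass at most $a_i$. By Proposition 2.3(ii), at most one atom passes through each point. On the other hand, no $R_i$ lies in a fiber, by Lemma 2.2(a), and $T$ has intersection number 1 with the fiber over $z$. Therefore
$$b(D)\ge\sum_{x\in\pi^{-1}(z)}\Big(\sum_ia_i\,m_x(R_i)-\max_{R_i\ni x}a_i\Big)=\sum_k(a_k-a_{k+1})\sum_{x\in\pi^{-1}(z)}\big(m_x(\Gamma_k)-1\big)^+ .$$
Any finite set of points $z$ can be separated by disks with disjoint closures. So Proposition 2.3(i) gives
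$$\sum_k(a_k-a_{k+1})\sum_{x\in\operatorname{Sing}\Gamma_k}\big(m_x(\Gamma_k)-1\big)<\infty .$$
By Lemma 5.3, $\sum_k(a_k-a_{k+1})d_k^2<\infty$. Finally,
$$\Gamma_k\cdot T_{>k}\le C\,d_k\sum_{i>k}a_i\deg R_i=C\,d_k\sum_{j>k}(a_j-a_{j+1})(d_j-d_k)\le C\sum_{j>k}(a_j-a_{j+1})d_j^2,$$
and the right side tends to 0. $\square$

**Remark 5.4.** The proof of Proposition 5.1 does not use the hypothesis on crossings. So for an arbitrary Zariski dense entire curve in a surface of general type, the current $T$ cannot be supported on an algebraic curve.
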